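\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\I}{\mathrm i}
\newcommand{\D}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}

\title{A Sharp Spectral Criterion for the Gaussian Density Theorem\\ and for Nearest-Neighbor Consistency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Gaussian measures on a separable Hilbert space for which the Lebesgue density theorem holds. They are exactly those whose covariance operator has a bounded number of eigenvalues in each dyadic interval. The same condition is equivalent to boundedness of the centered Hardy--Littlewood maximal operator on $L^p$ for $1<p<\infty$, to almost everywhere differentiation of $L^p$ functions, and to consistency of the nearest-neighbor estimator for all bounded measurable operators. The criterion covers all geometrically decaying spectra, whereas the sufficient condition of Ti\v{s}er (1988) requires faster than factorial decay. The main step is a pointwise bound of ball averages by Gaussian averages with a complex bandwidth. Finally, we show that the density theorem fails on the classical Wiener space with the supremum norm: there are open sets of arbitrarily small measure that have density one at almost every path.
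\end{abstract}

\section{Introduction}

Many estimators predict the output at a point by averaging the outputs observed at nearby inputs. In functional data analysis and operator learning, the inputs are drawn from a measure $\mu$ on an infinite-dimensional space $\cX$, and the standard model for $\mu$ is Gaussian. At the population level, such an estimator computes the \emph{ball average}
\begin{equation}\label{eq:A}
A_rf(x)=\frac{1}{\mu(B(x,r))}\int_{B(x,r)}f\D\mu .
\end{equation}
If $f$ is merely measurable, its success depends on whether $A_rf\to f$ as $r\to0$. One says that the \emph{density theorem} holds for $\mu$ if $A_r\one_E\to\one_E$ almost everywhere for every Borel set $E$.

In $\bbR^d$ this is true for every finite measure, by the Besicovitch covering theorem. In a Hilbert space, Preiss \cite{P} constructed a Gaussian measure for which it is false. Ti\v{s}er \cite{T} then proved that it is true when the covariance eigenvalues satisfy
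\begin{equation}\label{eq:tiser}
\lambda_{i+1}\le i^{-s}\lambda_i\qquad\text{for some }s>5/2 .
\end{equation}
We know of no substantially weaker sufficient condition in the literature, and \eqref{eq:tiser} excludes even $\lambda_i=2^{-i}$. These two results leave the following problem.

\begin{center}
\emph{For which Gaussian measures on a Hilbert space does the density theorem hold?}
\end{center}

We give a complete answer: it holds if and only if the number of eigenvalues in $[t,2t)$ is bounded uniformly in $t>0$.

Our analysis has a parallel in the minimax bounds of Adcock, Maier and Parhi \cite{AMP}. At a given resolution, they reduce an infinite-dimensional problem to finitely many rescaled eigencoordinates. Their histogram cuts the $i$th coordinate into about $\sqrt{\beta\lambda_i}$ pieces, for a common parameter $\beta$, and discards the trailing coordinates. Their hard instances depend on the retained coordinates only. We show that a ball also has a resolution $\beta$, but that its cutoff is soft: it retains the fraction $\beta\lambda_i/(1+\beta\lambda_i)$ of the $i$th coordinate. The outcome is decided by the half-resolved coordinates, those with $\beta\lambda_i\approx1$. If there are many, a set defined by these coordinates alone has exponentially small measure and yet almost fills a typical ball. If there are boundedly many at every resolution, a maximal inequality holds.

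\subsection{Motivations}

Minimax theory for operator learning assumes regularity of the target, such as Lipschitz continuity \cite{AMP,Liu} or holomorphy \cite{HWZ}; see \cite{BFN} for a survey. For discontinuous targets, such as class labels, the first question is whether a method converges at all. In $\bbR^d$, nearest-neighbor regression always does \cite{Stone}. In metric spaces, the standard consistency theorems assume convergence in measure of ball averages, known as the Besicovitch condition \cite{CG,FFL}. It is therefore useful to know for which input measures this assumption is automatic.

\subsection{Implications and related work}

\paragraph{Positive results.}
Under \eqref{eq:tiser}, Ti\v{s}er \cite{T} obtained almost everywhere differentiation of $L^p$ functions, $p>1$, using the dimension-free maximal inequality for Euclidean balls \cite{SS}. For $\lambda_{i+1}\le q\lambda_i$ with $q<1$, Preiss and Ti\v{s}er \cite{PT} obtained convergence in measure. Our main contribution is a maximal inequality, and hence almost everywhere convergence, under a condition that is weaker than both and is also necessary.

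\paragraph{Negative results.}
Large clusters of comparable eigenvalues drive the counterexamples of Preiss \cite{P} and of Preiss, Riss and Ti\v{s}er \cite{PRT}. In the latter, the failure is even uniform in the center of the ball. C\'erou and Guyader \cite{CG} observed that such examples make nearest neighbors inconsistent. Relatedly, maximal inequalities for the standard Gaussian measure on $\bbR^d$ deteriorate with $d$ \cite{CS}. Our negative results in Hilbert space use the same cluster mechanism, which we do not claim as new. We prove them in the form needed for an exact criterion, with clusters that grow arbitrarily slowly and with failure in measure. The supremum norm on Wiener space needs a different argument, and we know of no earlier result that decides this case.

\paragraph{Techniques.}
Exponential tilting is a classical tool for small ball probabilities \cite{Syt}, and the comparison of ball averages with a semigroup goes back to \cite{SS}. We combine the two by means of a band-limited majorant. To pass from $L^2$ to $L^p$ we use the bootstrap of Nagel, Stein and Wainger \cite{NSW}, in the form given by Duoandikoetxea and Rubio de Francia \cite{DR}.

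\subsection{Road map}

The results are stated in Section~\ref{sec:main}. They rest on a lower bound for ball averages (Section~\ref{sec:lower}) and an upper bound for the maximal function (Section~\ref{sec:upper}), which are combined in Section~\ref{sec:proofs}. Section~\ref{sec:wiener} treats Wiener space, and Section~\ref{sec:conclusion} lists remaining questions.

\section{Main results and discussion}\label{sec:main}

\subsection{Setup and assumptions}

\begin{assumption}[The measure]\label{ass:mu}
$\cX$ is a real, separable, infinite-dimensional Hilbert space. The measure $\mu$ is a centered Gaussian measure on $\cX$ whose covariance operator has eigenvalues $\lambda_1\ge\lambda_2\ge\cdots>0$ and an orthonormal eigenbasis $\{\phi_i\}$.
\end{assumption}

Any Gaussian measure with infinite-dimensional support reduces to this case by translation and restriction to its support. The coordinates $\xi_i(x)=\langle x,\phi_i\rangle/\sqrt{\lambda_i}$ are independent standard normal variables under $\mu$. Balls have positive measure and spheres have measure zero. We take balls to be closed, write $\|\cdot\|_p$ for the norm of $L^p_\mu$, and define $Mf=\sup_{r>0}A_r|f|$. The spectrum enters through
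\[
I_k=\{i:2^{-k}\le\lambda_i<2^{1-k}\},\qquad n_k=|I_k|,\qquad N=\sup_{k\in\mathbb Z}n_k .
\]

For the statistical statements, let $\cY\ne\{0\}$ be a separable Hilbert space and let $F:\cX\to\cY$ be bounded and Borel. We observe
\[
Y_i=F(X_i)+\sigma W_i,\qquad i=1,\dots,m,
\]
where $\sigma\ge0$ and the $X_i$ are i.i.d.\ with law $\mu$. The $W_i$ are i.i.d., centered and independent of the design, with $\bbE\|W_i\|_\cY^2=1$. The estimator $\widehat F_m(x)$ is the mean of the $Y_i$ over the $\kappa_m$ design points nearest to $x$. Its risk is
\[
\mathcal R_m(F)=\bbE\int_\cX\|\widehat F_m(x)-F(x)\|_\cY^2\D\mu(x).
\]

\begin{assumption}[The number of neighbors]\label{ass:knn}
The integers $1\le\kappa_m<m$, $m\ge2$, are nondecreasing, with $\kappa_m\to\infty$ and $\kappa_m/m\to0$.
\end{assumption}

We write $A\lesssim_p B$ if $A\le CB$ for a constant $C$ depending only on $p$, and similarly for other parameters.

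\subsection{Main results}\label{ss:main}

\begin{theorem}[Characterization]\label{thm:main}
Under Assumptions \ref{ass:mu} and \ref{ass:knn}, the following are equivalent.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $N<\infty$.
\item $M$ is bounded on $L^p_\mu$ for every $1<p<\infty$.
\item $A_rf\to f$ almost everywhere as $r\to0$, for every $p>1$ and $f\in L^p_\mu$.
\item $A_r\one_E\to\one_E$ almost everywhere as $r\to0$, for every Borel set $E$.
\item $A_r\one_E\to\one_E$ in measure as $r\to0$, for every Borel set $E$.
\item $\mathcal R_m(F)\to0$ as $m\to\infty$, for every bounded Borel $F:\cX\to\cY$.
\end{enumerate}
\end{theorem}

No upper bound on the size of the eigenvalues implies (a), since a rapidly decaying sequence may have unbounded multiplicities. When all bands are eventually large, the failure occurs at every small radius.

\begin{theorem}[Failure at all small radii]\label{thm:strong}
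Let Assumptions \ref{ass:mu} and \ref{ass:knn} hold and suppose that $n_k/\log k\to\infty$ as $k\to\infty$. For every $\epsilon>0$ there is an open set $E$ such that
\begin{equation}\label{eq:strong}
\mu(E)<\epsilon\qquad\text{and}\qquad\lim_{r\to0}A_r\one_E(x)=1\quad\text{for $\mu$-almost every }x .
\end{equation}
Moreover, $\liminf_m\mathcal R_m(y_0\one_E)\ge1-\epsilon$ for every unit vector $y_0\in\cY$.
\end{theorem}

\begin{remark}[Standard decay profiles]
Consider the spectra studied in \cite{AMP}. For $\lambda_i=\exp(-\tau i^\omega)$, the counts $n_k$ are bounded if $\omega\ge1$ and have order $k^{1/\omega-1}$ if $0<\omega<1$. Thus the density theorem holds exactly when $\omega\ge1$, and \eqref{eq:strong} holds otherwise. For $\lambda_i=i^{-\tau}$, $\tau>1$, the counts grow exponentially and \eqref{eq:strong} holds again.
\end{remark}

Our last result concerns a norm that is not diagonal in the eigencoordinates. Here balls and neighbors are taken in that norm.

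\begin{theorem}[Classical Wiener space]\label{thm:wiener}
Let $\cX=\{x\in C[0,1]:x(0)=0\}$ carry the supremum norm, let $\mu$ be the Wiener measure, and let Assumption~\ref{ass:knn} hold. Then the conclusions of Theorem~\ref{thm:strong} hold.
\end{theorem}

\section{Lower bounds on ball averages}\label{sec:lower}

Assumption~\ref{ass:mu} is in force until the end of Section~\ref{sec:proofs}. For $x\in\cX$ and $\beta>0$, define the \emph{radius at resolution $\beta$} by
\begin{equation}\label{eq:radius}
\varrho_x(\beta)^2=\sum_i\frac{\lambda_i}{1+\beta\lambda_i}+\sum_i\frac{\langle x,\phi_i\rangle^2}{(1+\beta\lambda_i)^2}+\frac{2R}{\beta},
\end{equation}
where $R$ is the universal constant from Lemma~\ref{lem:local} below. The function $\varrho_x$ decreases continuously from $\infty$ to $0$, so every ball has a unique resolution. This section proves the following estimate.

\begin{theorem}[A small set that fills most balls]\label{thm:lower}
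There are universal constants $c,C>0$ with the following property. For each $k$ with $n_k\ge1$, there are an open set $E_k$ and a Borel set $G_k$ such that $\mu(E_k)\le e^{-cn_k}$, $\mu(G_k^c)\le e^{-cn_k}$ and
\[
A_r\one_{E_k}(x)\ge1-\frac{C}{\sqrt{n_k}}\qquad\text{whenever }x\in G_k\text{ and }\varrho_x(2^{k+1})\le r\le\varrho_x(2^{k-1}).
\]
\end{theorem}

\subsection{Key ingredients}

For $\operatorname{Re}z>0$, put
\[
a_i=a_i(z)=\frac{z\lambda_i}{1+z\lambda_i},\qquad c_i=a_i(1-a_i).
\]
Integrating one coordinate at a time gives
\begin{equation}\label{eq:Z}
Z_z(x):=\int e^{-z\|x-y\|^2/2}\D\mu(y)=\prod_i(1+z\lambda_i)^{-1/2}e^{-a_i\xi_i(x)^2/2}.
\end{equation}
The product converges absolutely and is nonzero for every $x\in\cX$. For $f\in L^1_\mu$ we may therefore define
\[
K_zf(x)=\frac1{Z_z(x)}\int f(y)\,e^{-z\|x-y\|^2/2}\D\mu(y).
\]
For fixed $x$, this is holomorphic in $z$ and continuous in $f\in L^1_\mu$.

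When $z=\beta>0$, we have $K_\beta f(x)=\bbE_\nu f$ for a probability measure $\nu=\nu_{x,\beta}$. Under $\nu$, the coordinates $\xi_i(y)$ are independent, with
\begin{equation}\label{eq:nu}
\xi_i(y)\sim\mathcal N\big(a_i\xi_i(x),\,1-a_i\big).
\end{equation}
Let $T=\beta\|x-y\|^2/2$. Under $\nu$, the variable $2T$ is a sum of squares of independent normal variables with variances $a_i$ and squared means $b_i=c_i\xi_i(x)^2$. The mean and variance of $T$ are thus
\begin{equation}\label{eq:moments}
\bar T=\frac12\sum_i(a_i+b_i),\qquad v^2=\sum_i\Big(\frac{a_i^2}2+a_ib_i\Big).
\end{equation}

\begin{lemma}[Local estimates]\label{lem:local}
Let $\chi(s)=\bbE_\nu e^{-\I s(T-\bar T)}$. Then $|\chi(s)|\le e^{-s^2v^2/6}$ for $|s|\le1/2$. The same bound holds for the part of $T$ coming from any subset of the coordinates, with its own variance. Moreover, there is a universal $R>0$ such that
\[
\nu(|T-\bar T|\le R)\gtrsim(1+v)^{-1}.
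\]
\end{lemma}

\begin{proof}
The characteristic function of a squared normal variable gives
\[
\log\chi(s)=-\frac12\sum_i\Big(\log(1+\I sa_i)-\I sa_i+\frac{s^2a_ib_i}{1+\I sa_i}\Big).
\]
Since $0<a_i<1$, termwise Taylor expansion yields
\begin{equation}\label{eq:taylor}
\big|\log\chi(s)+\tfrac12s^2v^2\big|\le\tfrac23|s|^3v^2,\qquad|s|\le1/2 .
\end{equation}
This proves the first two claims.

Let $g(u)=(1-u^2/R_0^2)\big(\sin(u/8)/(u/8)\big)^4$, with $R_0$ so large that $\int g>0$. Then $g$ is even and integrable, $g\le\one_{[-R_0,R_0]}$, and its Fourier transform $\hat g$ is continuous and supported in $[-1/2,1/2]$. By Fourier inversion, \eqref{eq:taylor} and dominated convergence,
\[
v\,\bbE_\nu g(T-\bar T)=\frac1{2\pi}\int\hat g(t/v)\chi(t/v)\D t\longrightarrow\frac{\hat g(0)}{\sqrt{2\pi}}>0,\qquad v\to\infty,
\]
uniformly in all other parameters. This proves the last claim when $v\ge v_0$, for a universal $v_0$ and any $R\ge R_0$. For $v<v_0$, take $R=\max\{R_0,2v_0\}$ and use Chebyshev's inequality.
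\end{proof}

Let $r=\varrho_x(\beta)$. Then \eqref{eq:radius} says that $\beta r^2/2=\bar T+R$, so $B(x,r)=\{T-\bar T\le R\}$. With $h(u)=e^{u-R}\one_{\{u\le R\}}$, we obtain
\begin{equation}\label{eq:tilt}
\int_{B(x,r)}f\D\mu=Z_\beta(x)\,e^{\bar T+R}\,\bbE_\nu\big[f\,h(T-\bar T)\big],\qquad\frac1{1+v}\lesssim\bbE_\nu h(T-\bar T)\le1 .
\end{equation}
The next lemma is used in both directions of Theorem~\ref{thm:main}. It makes no assumption on the spectrum.

\begin{lemma}[Comparison of balls with Gaussian kernels]\label{lem:compare}
Let $0\le f\in L^1_\mu$ and $x\in\cX$.
\begin{enumerate}[label=(\roman*)]
\item For $0<\theta\le1/2$, we have $Mf(x)\lesssim_\theta\sup_{|\arg z|\le\theta}|K_zf(x)|$.
\item If $f$ depends only on the coordinates in a finite set $I$ and $r=\varrho_x(\beta)$, then
\[
A_rf(x)\lesssim\Big(1+|I|+\sum_{i\in I}\xi_i(x)^2\Big)^{1/2}K_\beta f(x).
\]
\end{enumerate}
\end{lemma}

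\begin{proof}
Convolve $e^{-|u|}$ with the Fej\'er kernel whose spectrum is $[-\theta,\theta]$. Since $e^{-|u-t|}\ge e^{-|u|}e^{-|t|}$, the result is at least a positive multiple of $e^{-|u|}$. As $h(u)\le e^{R-|u|}$, there is a bounded function $q_\theta$ such that
\[
h(u)\le\int_{-\theta}^\theta q_\theta(s)e^{-\I su}\D s,\qquad u\in\bbR .
\]
Let $r=\varrho_x(\beta)$. Because $f\ge0$, we may insert this majorant in \eqref{eq:tilt} to get
\begin{equation}\label{eq:fourier}
A_rf(x)\lesssim_\theta(1+v)\int_{-\theta}^\theta\Big|\bbE_\nu\big[f\,e^{-\I s(T-\bar T)}\big]\Big|\D s .
\end{equation}
By the definition of $K_z$, the expectation equals $\chi(s)K_{\beta(1+\I s)}f(x)$. Lemma~\ref{lem:local} gives $\int_{-\theta}^\theta|\chi|\lesssim(1+v)^{-1}$. Since every radius is of the form $\varrho_x(\beta)$, (i) follows.

For (ii), take $\theta=1/2$ and split $v^2=v_I^2+v_{I^c}^2$ according to the coordinates. By independence, the integrand in \eqref{eq:fourier} is at most $K_\beta f(x)\exp(-s^2v_{I^c}^2/6)$. Hence
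\[
A_rf(x)\lesssim\frac{1+v}{1+v_{I^c}}K_\beta f(x)\le(1+v_I)K_\beta f(x),
\]
and $v_I^2\le|I|+\sum_{i\in I}\xi_i(x)^2$ by \eqref{eq:moments}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

Write $n=n_k$ and define
\[
E_k=\Big\{y:\sum_{i\in I_k}\xi_i(y)^2<\frac{23n}{25}\Big\},\qquad
G_k=\Big\{x:\max_j\sum_{i\in I_k,\ i\le j}(\xi_i(x)^2-1)\le\frac n{25}\Big\}.
\]
Chernoff's bound gives $\mu(E_k)\le e^{-cn}$. Combined with Doob's maximal inequality, it also gives $\mu(G_k^c)\le e^{-cn}$.

Let $x\in G_k$ and $r=\varrho_x(\beta)$ with $2^{k-1}\le\beta\le2^{k+1}$. For $i\in I_k$ we have $1/2\le\beta\lambda_i\le4$, and so $c_i\ge4/25$. The numbers $a_i^2\in[0,1]$ are nonincreasing in $i$, so summation by parts gives $\sum_{i\in I_k}a_i^2(\xi_i(x)^2-1)\le n/25$. By \eqref{eq:nu},
\[
\bbE_\nu\sum_{i\in I_k}\xi_i(y)^2=n-\sum_{i\in I_k}c_i+\sum_{i\in I_k}a_i^2(\xi_i(x)^2-1)\le\frac{22n}{25}.
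\]
The variance of this sum under $\nu$ is at most $\sum_{i\in I_k}(2+4\xi_i(x)^2)\le7n$. Chebyshev's inequality gives $K_\beta\one_{E_k^c}(x)\lesssim1/n$. Lemma~\ref{lem:compare}(ii) now yields $A_r\one_{E_k^c}(x)\lesssim1/\sqrt n$. \qed

\section{Upper bounds on the maximal function}\label{sec:upper}

\begin{theorem}[Maximal inequality]\label{thm:upper}
If $N<\infty$ and $1<p<\infty$, then $\|Mf\|_p\lesssim_{N,p}\|f\|_p$ for all $f\in L^p_\mu$.
\end{theorem}

By Lemma~\ref{lem:compare}(i), the task is to control $K_z$ on a sector. In this section, implicit constants may depend on $N$ and on the Lebesgue exponents. The hypothesis is used only through the bound
\begin{equation}\label{eq:sum}
\sup_{\beta>0}\sum_i\min\{\beta\lambda_i,(\beta\lambda_i)^{-1}\}^{1/2}\lesssim1,
\end{equation}
which follows by summing a geometric series over the bands $I_k$.

\subsection{Estimates at a single resolution}

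A \emph{polynomial} will mean a polynomial in finitely many $\xi_i$. Let $\{H_\alpha\}$ be the orthonormal Hermite basis of $L^2_\mu$, indexed by finitely supported multi-indices. Define a self-adjoint operator $L$ by
\[
LH_\alpha=\ell(\alpha)H_\alpha,\qquad\ell(\alpha)=\sum_i\alpha_i/\lambda_i .
\]
It suffices to prove the next two lemmas for polynomials. Indeed, polynomials are dense, and convergence in $L^1_\mu$ implies pointwise convergence of the images under $K_z$, so Fatou's lemma applies.

\begin{lemma}[Complex resolution]\label{lem:complex}
If $|\arg z|\le\pi/3$, then $\|K_zf\|_2\lesssim\|f\|_2$.
\end{lemma}

\begin{proof}
On polynomials, $K_z$ is a tensor product of univariate operators. Fix a coordinate, drop its index and write $u=z\lambda$. The Hermite generating function is $\mathcal E_s(\xi)=e^{s\xi-s^2/2}=\sum_nH_n(\xi)s^n/\sqrt{n!}$. A Gaussian integral shows that the univariate operator acts by
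\begin{equation}\label{eq:generating}
\mathcal E_s\mapsto e^{-cs^2/2}\mathcal E_{as},\qquad a=\frac u{1+u},\quad c=\frac u{(1+u)^2}.
\end{equation}
Consider the Fock space of entire functions with norm $\|g\|^2=\pi^{-1}\int_{\mathbb C}|g(s)|^2e^{-|s|^2}\D s$, where $\D s$ is area measure. The functions $s^n/\sqrt{n!}$ form an orthonormal basis. By \eqref{eq:generating}, the Hermite matrix of our operator is the transpose of the matrix of
\[
Sg(s)=e^{-cs^2/2}g(as).
\]
The two operators therefore have the same norm.

Since $2\operatorname{Re}u\ge|u|$, we have
\[
1-|a|^2-|c|=\frac{1+2\operatorname{Re}u-|u|}{|1+u|^2}\ge\frac1{|1+u|^2}.
\]
Consequently,
\[
\|Sg\|^2\le\frac1\pi\int_{\mathbb C}|g(as)|^2e^{-|as|^2}\,e^{-|s|^2/|1+u|^2}\D s .
\]
Dropping the last factor gives $\|S\|\le1/|a|=|1+1/u|$. Using instead the pointwise bound $|g(s)|^2e^{-|s|^2}\le\|g\|^2$ gives $\|S\|\le|1+u|$. Hence $\|S\|\le1+\min\{|u|,|u|^{-1}\}$. By \eqref{eq:sum}, the product of these bounds over all coordinates is uniformly bounded.
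\end{proof}

\begin{lemma}[Real resolution]\label{lem:real}
For $\beta>0$, we have $\|K_\beta f\|_1\lesssim\|f\|_1$ and
\begin{equation}\label{eq:freq}
\|K_\beta f\|_2\lesssim\|(1+L/\beta)^{-1/4}f\|_2,\qquad
\|K_\beta f-f\|_2\lesssim\|\min\{1,L/\beta\}^{1/4}f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: A family of Markov operators.}
Let $\gamma=(\gamma_i)$ and $w=(w_i)$ be nonnegative sequences with $w_i\le1/2$ and $\gamma_i^2+w_i\le1$. For functions of finitely many coordinates, set
\[
\Gamma_{\gamma,w}f(\xi)=\bbE f\Big(\big(\gamma_i\xi_i+(1-\gamma_i^2-w_i)^{1/2}\zeta_i\big)_i\Big),
\]
where the $\zeta_i$ are independent standard normal variables. The density of $\mathcal N(0,1-w_i)$ with respect to $\mathcal N(0,1)$ is at most $(1-w_i)^{-1/2}\le e^{w_i}$. By Jensen's inequality,
\begin{equation}\label{eq:Gamma}
\|\Gamma_{\gamma,w}f\|_p^p\le e^{\sum_iw_i}\|f\|_p^p,\qquad p=1,2 .
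\end{equation}
By \eqref{eq:nu}, $K_\beta=\Gamma_{a,c}$. Moreover,
\[
c_i\le a_i^{1/2}(1-a_i)\le\min\big\{\tfrac12,(\beta\lambda_i)^{1/2},(\beta\lambda_i)^{-1}\big\}.
\]
Thus \eqref{eq:sum} bounds $\sum_ic_i$ and $\sum_ia_i^{1/2}(1-a_i)$, and the $L^1$ estimate follows.

\smallskip\noindent\emph{Step 2: High frequencies.}
In each coordinate, $\Gamma_{\gamma,w}$ maps $\mathcal E_s$ to $e^{-ws^2/2}\mathcal E_{\gamma s}$. It follows that
\[
K_\beta=\Gamma_{a^{3/4},\,a^{1/2}(1-a)}\ \Gamma_{a^{1/4},\,0}.
\]
The first factor is uniformly bounded on $L^2_\mu$ by \eqref{eq:Gamma}. The second multiplies $H_\alpha$ by
\[
\prod_i\big(1+1/(\beta\lambda_i)\big)^{-\alpha_i/4}\le(1+\ell(\alpha)/\beta)^{-1/4}.
\]
This proves the first estimate in \eqref{eq:freq}.

\smallskip\noindent\emph{Step 3: Low frequencies.}
Write $f=\sum_\alpha f_\alpha H_\alpha$. The part of $f$ with $\ell(\alpha)>\beta$ is handled by the boundedness of $K_\beta$, so assume that $f_\alpha=0$ for these $\alpha$. Let $Q=\frac12\sum_ic_i\partial_{\xi_i}^2$. The action on generating functions gives $\partial_t\Gamma_{a,tc}=-\Gamma_{a,tc}Q$, whence
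\[
K_\beta f-f=(\Gamma_{a,0}f-f)-\int_0^1\Gamma_{a,tc}Qf\D t .
\]
The first term has norm at most $\|(L/\beta)f\|_2$, because $0\le1-\prod_ia_i^{\alpha_i}\le\ell(\alpha)/\beta$. The second has norm $\lesssim\|Qf\|_2$ by \eqref{eq:Gamma}. With $e_i$ the $i$th unit vector,
\[
(Qf)_\alpha=\frac12\sum_ic_i\sqrt{(\alpha_i+1)(\alpha_i+2)}\,f_{\alpha+2e_i}.
\]
This vanishes unless $\ell(\alpha)\le\beta$. In that case $\sum_ic_i(\alpha_i+1)\le\ell(\alpha)/\beta+\sum_ic_i\lesssim1$. The Cauchy--Schwarz inequality therefore gives
\[
\|Qf\|_2^2\lesssim\sum_\alpha\sum_ic_i(\alpha_i+2)|f_{\alpha+2e_i}|^2\le\sum_\alpha\frac{\ell(\alpha)}\beta|f_\alpha|^2 .
\]
Since $\ell(\alpha)/\beta\le1$ whenever $f_\alpha\neq0$, the second estimate in \eqref{eq:freq} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

Let $P_t=e^{-tL}$. By Mehler's formula, $P_t=\Gamma_{\gamma,0}$ with $\gamma_i=e^{-t/\lambda_i}$. This is a strongly continuous, self-adjoint Markov semigroup on $L^2_\mu$. For every such semigroup and $1<p<\infty$, Stein's maximal and Littlewood--Paley theorems \cite[Chapters III and IV]{S70} state that
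\begin{equation}\label{eq:stein}
\Big\|\sup_{t>0}|P_tf|\Big\|_p+\Big\|\Big(\int_0^\infty t\,|\partial_tP_tf|^2\D t\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .
\end{equation}
Put $\Delta_l=P_{2^{-l-1}}-P_{2^{-l}}$ for $l\in\mathbb Z$. Then $f=\int f\D\mu+\sum_l\Delta_lf$ in $L^2_\mu$. By \eqref{eq:stein} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:LP}
\|(\Delta_lf)_l\|_{L^p(\ell^2)}\lesssim\|f\|_p .
\end{equation}

Let $\omega(z)=z/(1+z)^2$. For $|\arg z|\le\pi/3$ and $j\in\mathbb Z$, define
\[
\mathcal T_zf=\omega(z)\big((K_{2^kz}-P_{2^{-k}})f\big)_k,\qquad
\mathcal T_{z,j}f=\omega(z)\big((K_{2^kz}-P_{2^{-k}})\Delta_{k+j}f\big)_k .
\]
Here $k$ runs over an arbitrary finite subset of $\mathbb Z$. No constant will depend on this subset, so the resulting bounds extend to all $k$ by monotone convergence. Since $K_z$ and $P_t$ fix constants, $\mathcal T_zf=\sum_j\mathcal T_{z,j}f$ for $f\in L^2_\mu$. We write $\|\mathcal T_{z,j}\|_{(p)}$ for the operator norm from $L^p_\mu$ to $L^p_\mu(\ell^2)$.

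\smallskip\noindent\emph{Step 1: Estimates in $L^2$.}
Lemma~\ref{lem:complex} and \eqref{eq:LP} give
\begin{equation}\label{eq:Tcomplex}
\|\mathcal T_{z,j}\|_{(2)}\lesssim1,\qquad|\arg z|\le\pi/3 .
\end{equation}
Now let $z>0$. Both estimates in \eqref{eq:freq} also hold with $P_{1/\beta}$ in place of $K_\beta$. Apply the second when $j\le0$ and the first when $j>0$. With $l=k+j$, this gives
\[
\|(K_{2^kz}-P_{2^{-k}})\Delta_lf\|_2\lesssim\max\{z,z^{-1}\}^{1/4}\,2^{-|j|/4}\,\|(2^{-l}L)^{\pm1/4}\Delta_lf\|_2,
\]
where the plus sign is taken for $j\le0$. The operator $\Delta_l$ is the multiplier $e^{-t/2}-e^{-t}\le\min\{t,t^{-1}\}$, evaluated at $t=2^{-l}L$. Hence $\sum_l\|(2^{-l}L)^{\pm1/4}\Delta_lf\|_2^2\lesssim\|f\|_2^2$. Since $\omega(z)\le\min\{z,z^{-1}\}$, we conclude that
\begin{equation}\label{eq:Treal}
\|\mathcal T_{z,j}\|_{(2)}\lesssim2^{-|j|/4},\qquad z>0 .
\end{equation}

\smallskip\noindent\emph{Step 2: Lowering the exponent.}
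Call $q\in(1,2]$ \emph{admissible} if there is $\delta>0$ such that $\|\mathcal T_{z,j}\|_{(q)}\lesssim2^{-\delta|j|}$ uniformly in $z>0$ and $j$. By \eqref{eq:Treal}, the exponent $2$ is admissible.

Let $q$ be admissible. Summing over $j$ and using \eqref{eq:stein}, we find that
\[
\Big\|\sup_{k\in\mathbb Z}K_{2^kz}|f|\Big\|_q\lesssim\|f\|_q
\]
for $1\le z\le2$. The left side is unchanged when $z$ is doubled, so the bound holds for all $z>0$. By positivity, the map $(g_k)_k\mapsto(K_{2^kz}g_k)_k$ is bounded on $L^q(\ell^\infty)$. It is bounded on $L^1(\ell^1)$ by Lemma~\ref{lem:real}. The Riesz--Thorin theorem for mixed norms \cite{BP} shows that it is bounded on $L^{q_*}(\ell^2)$, where
\[
\frac1{q_*}=\frac12\Big(1+\frac1q\Big).
\]
The same argument applies to $(P_{2^{-k}})_k$. Thus \eqref{eq:LP} gives $\|\mathcal T_{z,j}\|_{(q_*)}\lesssim1$. Interpolating with \eqref{eq:Treal}, we see that every exponent in $(q_*,2]$ is admissible. Since $1-1/q_*=(1-1/q)/2$, iteration shows that every exponent in $(1,2]$ is admissible.

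\smallskip\noindent\emph{Step 3: Leaving the real axis.}
Fix $1<q<p<2$ and define $\vartheta\in(0,1)$ by $1/p=(1-\vartheta)/q+\vartheta/2$. For $f\in L^2_\mu$, the map $z\mapsto\mathcal T_{z,j}f\in L^2(\ell^2)$ is bounded and continuous on $|\arg z|\le\pi/3$, and holomorphic inside. This is clear for polynomials, and follows in general from \eqref{eq:Tcomplex}.

We apply Stein's interpolation theorem \cite{S56} in the variable $\log z$. On $\arg z=0$ we use the admissibility of $q$, and on $\arg z=\pm\pi/3$ we use \eqref{eq:Tcomplex}. The result is
\[
\|\mathcal T_{z,j}\|_{(p)}\lesssim2^{-(1-\vartheta)\delta|j|},\qquad\arg z=\pm\vartheta\pi/3 .
\]
By the three-lines theorem, the same bound holds between these two rays. Set $\theta=\vartheta/2$. Summation over $j$ gives, for bounded $f$,
\begin{equation}\label{eq:sector}
\|\mathcal T_zf\|_{L^p(\ell^2)}\lesssim\|f\|_p,\qquad|\arg z|\le2\theta .
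\end{equation}

\smallskip\noindent\emph{Step 4: Taking the supremum.}
Let $\Omega=\{1\le|z|\le2,\ |\arg z|\le\theta\}$, and let $\mathcal C$ be the boundary of $\{1/2\le|z|\le4,\ |\arg z|\le2\theta\}$. The sets $2^k\Omega$ cover the sector $|\arg z|\le\theta$, and $|\omega|$ is bounded below on $\Omega$. Applying Cauchy's integral formula to each component of $\mathcal T_zf(x)$, we obtain
\[
\sup_{|\arg z|\le\theta}|K_zf(x)|\lesssim\sup_k|P_{2^{-k}}f(x)|+\int_{\mathcal C}\|\mathcal T_zf(x)\|_{\ell^2}\,|\mathrm dz| .
\]
By \eqref{eq:stein}, \eqref{eq:sector} and Minkowski's inequality, the right side has $L^p_\mu$ norm $\lesssim\|f\|_p$. Lemma~\ref{lem:compare}(i) proves the theorem for bounded $f\ge0$, and monotone convergence extends it to $L^p_\mu$. The range $p\ge2$ follows by Marcinkiewicz interpolation with $\|Mf\|_\infty\le\|f\|_\infty$. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:strong}}\label{sec:proofs}

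We first recall how nearest neighbors relate to ball averages. Fix $x$, and let $\rho=\rho_m(x)$ be the distance from $x$ to its $(\kappa_m+1)$st nearest design point. Since spheres are null, $U=\mu(B(x,\rho))$ is the $(\kappa_m+1)$st order statistic of $m$ uniform variables. Hence
\begin{equation}\label{eq:U}
\bbE U=\frac{\kappa_m+1}{m+1},\qquad\bbE U^{-1}=\frac m{\kappa_m}.
\end{equation}
In particular, $\rho\to0$ in probability. Given $\rho$, the $\kappa_m$ nearest points, listed in random order, are i.i.d.\ with law $\mu$ conditioned on $B(x,\rho)$. Jensen's inequality therefore gives
\begin{align}
\mathcal R_m(F)&\le\frac{\sigma^2}{\kappa_m}+\int_\cX\bbE\Big[A_\rho\big(\|F-F(x)\|_\cY^2\big)(x)\Big]\D\mu(x),\label{eq:riskupper}\\
\mathcal R_m(y_0\one_E)&\ge\int_{E^c}\big(\bbE A_\rho\one_E(x)\big)^2\D\mu(x),\qquad\|y_0\|_\cY=1 .\label{eq:risklower}
\end{align}

\subsection{Sufficiency}

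Theorem~\ref{thm:upper} is the implication (a)$\Rightarrow$(b). For $f\in L^p_\mu$ and bounded continuous $g$,
\[
\limsup_{r\to0}|A_rf-f|\le M(f-g)+|f-g| .
\]
Such $g$ are dense in $L^p_\mu$ for $p<\infty$, so (b) implies (c). The implications (c)$\Rightarrow$(d)$\Rightarrow$(e) are immediate.

For (c)$\Rightarrow$(f), apply (c) to $\|F-y\|_\cY$ for every $y$ in a countable dense subset of $\cY$. The triangle inequality gives $A_r(\|F-F(x)\|_\cY)(x)\to0$ for almost every $x$. Since $F$ is bounded, (f) follows from \eqref{eq:riskupper} and bounded convergence.

\subsection{Necessity}

Suppose that $N=\infty$ and fix $0<\epsilon<1$. Choose an infinite set $\mathcal K\subset\mathbb N$ with $\sum_{k\in\mathcal K}e^{-cn_k}<\epsilon$, and put $E=\bigcup_{k\in\mathcal K}E_k$. Then $\mu(E)<\epsilon$. All limits below are along $k\in\mathcal K$. Write
\[
\beta=2^k,\qquad V=\sum_ia_i(\beta)^2 .
\]
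Since $V\ge n_k/4$, we have $V\to\infty$.

\smallskip\noindent\emph{Step 1: Failure of (e).}
Let $r_k^2=\int\varrho_x(\beta)^2\D\mu(x)$, so that $r_k\to0$. Every term in \eqref{eq:radius} decreases in $\beta$. Keeping only the first sum, we find that
\[
\beta\big(\varrho_x(\beta/2)^2-\varrho_x(\beta)^2\big)\ge V/2,\qquad
\beta\big(\varrho_x(\beta)^2-\varrho_x(2\beta)^2\big)\ge V/2 .
\]
Under $\mu$, the variance of $\beta\varrho_x(\beta)^2$ is $2\sum_ic_i^2\le2V$. By Chebyshev's inequality, $\varrho_x(2\beta)\le r_k\le\varrho_x(\beta/2)$ outside a set of measure at most $8/V$. Theorem~\ref{thm:lower} gives $A_{r_k}\one_E\to1$ in measure. Since $\mu(E)<1$, (e) fails.

\smallskip\noindent\emph{Step 2: The mass of a ball at a given resolution.}
For $t>0$, let $p_x(t)=\mu(B(x,\varrho_x(t)))$. By \eqref{eq:Z}, \eqref{eq:moments} and \eqref{eq:tilt},
\[
-\log p_x(t)=J_x(t)+O\big(\log(2+v)\big),\qquad
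J_x(t)=\frac12\sum_i\big(\log(1+t\lambda_i)-a_i(t)+a_i(t)^2\xi_i(x)^2\big),
\]
where $v$ is evaluated at $(x,t)$ and the implicit constant is universal. For $\beta/2\le t\le2\beta$ we have $a_i(\beta)/2\le a_i(t)\le2a_i(\beta)$. Therefore
\[
tJ_x'(t)\ge\frac12\sum_ia_i(t)^2\ge\frac V8,\qquad\int v^2\D\mu\le6V .
\]
In particular, $J_x$ increases by at least $V/12$ on each of $[\beta/2,\beta]$ and $[\beta,2\beta]$. Under $\mu$, the variable $J_x(\beta)$ has mean $\bar J\ge V/2$ and variance at most $V/2$. It follows that, outside a set of $x$ whose measure tends to zero,
\begin{equation}\label{eq:window}
p_x(2\beta)<e^{-\bar J-V/24},\qquad p_x(\beta/2)>e^{-\bar J+V/24}.
\end{equation}

\smallskip\noindent\emph{Step 3: Failure of (f).}
Let $m=m(k)$ be the least integer with $m/\kappa_m\ge e^{\bar J}$. Then $m\to\infty$. Since $\kappa_m$ is nondecreasing, minimality gives $m/\kappa_m\le2e^{\bar J}$. By \eqref{eq:U} and Markov's inequality, $|\log U+\bar J|\le V/24$ with probability at least $1-4e^{-V/24}$. On this event, \eqref{eq:window} implies $\varrho_x(2\beta)\le\rho\le\varrho_x(\beta/2)$. By Theorem~\ref{thm:lower}, $A_\rho\one_E(x)\to1$ in probability, jointly over $x\sim\mu$ and the design. Now \eqref{eq:risklower} gives $\limsup_m\mathcal R_m(y_0\one_E)\ge1-\epsilon$. This completes the proof of Theorem~\ref{thm:main}. \qed

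\begin{proof}[Proof of Theorem \ref{thm:strong}]
The hypothesis gives $\sum_{k\ge1}e^{-cn_k}<\infty$. Let $E=\bigcup_{k\ge k_0}E_k$, with $k_0$ so large that $\mu(E)<\epsilon$. By the Borel--Cantelli lemma, almost every $x$ lies in $G_k$ for all large $k$. For any $k_1$, the intervals $[\varrho_x(2^{k+1}),\varrho_x(2^{k-1})]$ with $k\ge k_1$ cover all sufficiently small radii. Thus Theorem~\ref{thm:lower} gives \eqref{eq:strong}. The risk bound follows from \eqref{eq:risklower}, because $\rho\to0$ in probability.
\end{proof}

\section{Further discussion: the classical Wiener space}\label{sec:wiener}

We now prove Theorem~\ref{thm:wiener}. There is no product formula for the supremum norm, so we use convexity to find the half-resolved directions.

Let $\lambda_i=\pi^{-2}(i-\frac12)^{-2}$, $\phi_i$ and $\xi_i$ be the eigenvalues, eigenfunctions and coordinates of $\mu$ in $L^2[0,1]$. For $u\in\ell^2$, write $\tilde u=\sum_i\sqrt{\lambda_i}u_i\phi_i\in\cX$ for the corresponding Cameron--Martin vector and $\langle u,\xi\rangle=\sum_iu_i\xi_i$. Let $\mu_{x,r}$ be $\mu$ conditioned on $B(x,r)$, and put $\psi_x(r)=-\log\mu(B(x,r))$.

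\subsection{Key ingredients}

We use three standard facts; see \cite{Bog} for the Gaussian inequalities involved.

\begin{enumerate}[label=(G\arabic*)]
\item Gaussian measures are log-concave. Hence $\psi_x$ is convex, and in particular spheres are null. Also, the law of $(\xi_1,\dots,\xi_d)$ under $\mu_{x,r}$ has a log-concave density with respect to the standard Gaussian measure. It is therefore a $1$-Lipschitz image of that measure \cite{Caf}. So, under $\mu_{x,r}$, a $1$-Lipschitz function of $(\xi_1,\dots,\xi_d)$ has variance at most $1$, and exceeds its mean by $t$ or more with probability at most $e^{-t^2/2}$.

\item Let $g$ be Borel, with $|g(x+\tilde u)-g(x)|\le\Lambda\|u\|_{\ell^2}$ for all $x$ and $u$. Then $\mu(g>\int g\D\mu+t)\le e^{-t^2/(2\Lambda^2)}$, and the Poincar\'e inequality $\operatorname{Var}_\mu g\le\int\|\nabla g\|_{\ell^2}^2\D\mu$ holds, where $\nabla$ is the gradient in $u$.

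\item There is a constant $C_0$ such that, for $0<r\le1$,
\[
\int\psi_x(r)\D\mu(x)\le C_0r^{-2},\qquad\mu\big(\{x:\psi_x(r)>C_0r^{-2}\}\big)\le e^{-1/(2r^2)} .
\]
\end{enumerate}

Estimates of type (G3) appear in \cite{DL}, and the argument is short. Put $b=\psi_0(r/2)$, so that $b\lesssim r^{-2}$ by the classical small ball estimate. By the Gaussian isoperimetric inequality, outside a set of measure $e^{-s^2/2}$ the point $x$ is within distance $r/2$ of some $\tilde u$ with $\|u\|_{\ell^2}\le\sqrt{2b}+s$. The Cameron--Martin formula then gives $\psi_x(r)\le b+\|u\|_{\ell^2}^2/2\le3b+s^2$. Both bounds follow.

\subsection{Proof of Theorem \ref{thm:wiener}}

Let $r$ be small, set $d=\lfloor1/(2\pi^2r^2)\rfloor$, and let $\Pi$ be the projection of $\ell^2$ onto the first $d$ coordinates. Let $\Sigma_x$ be the covariance operator of $(\xi_i)_{i\ge1}$ under $\mu_{x,r}$. By (G1), $0\le\Sigma_x\le\mathrm{Id}$ on $\ell^2$.

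\smallskip\noindent\emph{Step 1: Many directions are half resolved.}
The supremum norm dominates the $L^2$ norm, so $\sum_i\lambda_i\langle\Sigma_xe_i,e_i\rangle\le r^2$. Since $\lambda_d\ge(\pi d)^{-2}$, we get $\tr(\Pi\Sigma_x)\le d/2$. Therefore
\begin{equation}\label{eq:top}
\tr\big(\Pi\,\one_{(3/4,1]}(\Sigma_x)\big)\le2d/3 .
\end{equation}
Let $0<\delta<1/(2e)$, and consider a $q$-dimensional subspace of the range of $\one_{[0,\delta)}(\Sigma_x)$. By Markov's inequality, the component of $\xi$ in this subspace lies in a Euclidean ball of radius $\sqrt{2\delta q}$ with $\mu_{x,r}$-probability at least $1/2$. A volume estimate shows that such a ball has standard Gaussian measure at most $(2e\delta)^{q/2}$. Thus $\mu(B(x,r))\le2(2e\delta)^{q/2}$, and
\[
\operatorname{rank}\one_{[0,\delta)}(\Sigma_x)\le\frac{2(\psi_x(r)+\log2)}{\log(1/(2e\delta))}.
\]
By (G3), we can fix a universal $\delta$ for which the right side has mean at most $d/6$ for all small $r$. Since $t-t^2\ge(\delta/4)\one_{[\delta,3/4]}(t)$ on $[0,1]$, this and \eqref{eq:top} give
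\begin{equation}\label{eq:half}
\int\tr\big(\Pi(\Sigma_x-\Sigma_x^2)\big)\D\mu(x)\ge\frac\delta4\Big(d-\frac{2d}3-\frac d6\Big)=\frac{\delta d}{24}.
\end{equation}

\smallskip\noindent\emph{Step 2: Conditioning loses energy.}
Let $f$ be a $1$-Lipschitz function of $(\xi_1,\dots,\xi_d)$. The Cameron--Martin formula gives
\[
A_rf(x+\tilde u)=\frac{\int f(y+\tilde u)\,e^{-\langle u,\xi(y)\rangle}\D\mu_{x,r}(y)}{\int e^{-\langle u,\xi(y)\rangle}\D\mu_{x,r}(y)} .
\]
Differentiating under the integrals, we obtain, for every $x$,
\begin{equation}\label{eq:derivative}
\partial_{\tilde u}A_rf(x)=A_r(\partial_{\tilde u}f)(x)-\operatorname{Cov}_{\mu_{x,r}}\big(f,\langle u,\xi\rangle\big).
\end{equation}
By (G1), $A_rf$ satisfies the hypothesis of (G2) with $\Lambda=2$. For $f=\xi_i$, identity \eqref{eq:derivative} reads $\nabla A_r\xi_i(x)=(\mathrm{Id}-\Sigma_x)e_i$. The function $A_r\xi_i$ is odd, so its mean is zero. The Poincar\'e inequality and \eqref{eq:half} now yield
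\begin{align*}
\sum_{i\le d}\int A_r(\xi_i^2)\D\mu
&=\sum_{i\le d}\int\big(\langle\Sigma_xe_i,e_i\rangle+(A_r\xi_i(x))^2\big)\D\mu(x)\\
&\le\int\tr\big(\Pi(\Sigma_x+(\mathrm{Id}-\Sigma_x)^2)\big)\D\mu(x)\le\Big(1-\frac\delta{24}\Big)d .
\end{align*}

\smallskip\noindent\emph{Step 3: One radius.}
Let $f=(\sum_{i\le d}\xi_i^2)^{1/2}$ and $\eta=\delta/144$. By Step 2 and Jensen's inequality, $\int A_rf\D\mu\le(1-3\eta)\sqrt d$. By (G2), $A_rf(x)\le(1-2\eta)\sqrt d$ outside a set of measure at most $e^{-\eta^2d/8}$. For all $x$ outside this set, (G1) gives
\begin{equation}\label{eq:oneradius}
\mu_{x,r}(E(r)^c)\le e^{-\eta^2d/2},\qquad\text{where }E(r)=\{f<(1-\eta)\sqrt d\}.
\end{equation}
The set $E(r)$ is open, and $\mu(E(r))\le e^{-c'd}$ for a universal $c'>0$ by Chernoff's bound.

\smallskip\noindent\emph{Step 4: All radii.}
Let $r_j=(1-\tau)^j$, and let $d_j$ be the corresponding dimensions. We fix $0<\tau<1/2$ so small that $8\tau C_0r_j^{-2}\le\eta^2d_j/4$ for all large $j$. Put $E=\bigcup_{j\ge j_0}E(r_j)$, with $j_0$ so large that $\mu(E)<\epsilon$.

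By the Borel--Cantelli lemma, for almost every $x$ and all large $j$, both \eqref{eq:oneradius} at radius $r_j$ and the bound $\psi_x(r_j/2)\le4C_0r_j^{-2}$ hold. Since $\psi_x$ is convex and nonnegative,
\[
\psi_x(r_{j+1})-\psi_x(r_j)\le2\tau\,\psi_x(r_j/2)\le\eta^2d_j/4 .
\]
Hence, for $r_{j+1}\le r\le r_j$,
\[
A_r\one_{E^c}(x)\le e^{\psi_x(r_{j+1})-\psi_x(r_j)}\,\mu_{x,r_j}(E(r_j)^c)\le e^{-\eta^2d_j/4}.
\]
This proves \eqref{eq:strong}. The derivations of \eqref{eq:U} and \eqref{eq:risklower} used only that balls have positive measure and spheres are null, so the risk bound follows as before. \qed

\section{Conclusion}\label{sec:conclusion}

For Gaussian measures on a Hilbert space, the density theorem, the maximal inequality and nearest-neighbor consistency are all governed by one quantity: the number of eigencoordinates that a ball resolves only partially. They hold for geometrically decaying spectra and fail for algebraic and stretched-exponential ones.

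Three questions are left open. First, Theorem~\ref{thm:upper} does not reach $p=1$, and we do not know whether $N<\infty$ implies almost everywhere differentiation of all integrable functions. Second, Section~\ref{sec:wiener} suggests a criterion for general Banach norms in terms of $\Sigma_x-\Sigma_x^2$, but we have no positive result in that setting. Third, our single-resolution estimates use the Gaussian structure, and it would be interesting to extend them to the more general product measures of \cite{AMP}.

\end{document}
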